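# Sharp $L^p$ estimates for elliptic systems on Lipschitz domains, with counterexamples for convex domains and the Stokes system

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge4$ we determine the exact ranges of $p$ for which the Calderón–Zygmund estimate and the $L^p$ Dirichlet, regularity and Neumann estimates hold for all symmetric second-order systems with constant coefficients on Lipschitz domains. In particular, the ranges obtained by Shen in 2006–2007 cannot be improved. We also show that the Calderón–Zygmund estimate can fail for such systems on convex domains. Finally, the weak maximum principle fails on Lipschitz domains for some Lamé systems in every dimension $d\ge4$, for every Lamé system other than the Laplacian in high dimensions, and for the Stokes system when $d\ge36$.

## 1. Introduction

A *symmetric system* is an operator $Lu=\operatorname{div}(A\nabla u)$, where $u$ has $N$ components and $A$ is a constant, real, symmetric, positive definite linear map of $\mathbb R^{N\times d}$. Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain with connected boundary, and let $u^*$ denote the nontangential maximal function of $u$. For $1<p<\infty$ there are four basic estimates for $H^1$ weak solutions.

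* $(CZ_p)$: $\|\nabla u\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}$ when $Lu=\operatorname{div}f$ with $f$ bounded. The boundary condition is either $u=0$ (Dirichlet) or $(A\nabla u-f)\nu=0$ (Neumann).
* $(D_p)$: $\|u^*\|_{L^p(\partial\Omega)}\le C\|g\|_{L^p(\partial\Omega)}$ when $Lu=0$ and $u=g$ on $\partial\Omega$, with $g\in C^\infty(\mathbb R^d)$.
* $(R_p)$: $\|(\nabla u)^*\|_{L^p(\partial\Omega)}\le C\|g\|_{W^{1,p}(\partial\Omega)}$ for the same problem.
* $(N_p)$: $\|(\nabla u)^*\|_{L^p(\partial\Omega)}\le C\|g\|_{L^p(\partial\Omega)}$ when $Lu=0$ and $(A\nabla u)\nu=g$, with $g$ bounded and of mean zero.

### Previous results

Dong, Yang and Yang [DYY] proved the BMO endpoint of $(CZ_p)$ under a logarithmic flatness condition on $\partial\Omega$, and observed that their proof covers systems. Without flatness, the sharp range for scalar equations in dimension $d\ge3$ is $3/2-\varepsilon<p<3+\varepsilon$ (see [S2, G1]). This paper concerns what survives without flatness for systems.

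The $L^2$ theory for systems, including the Stokes system, is due to Dahlberg, Fabes, Kenig, Verchota and Gao [DKV, FKV, Gao]. For $d=3$, Dahlberg and Kenig [DK] obtained the optimal ranges and the weak maximum principle
$$\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^\infty(\partial\Omega)}.$$
Shen [S1] proved this principle for the three-dimensional Stokes system.

For $d\ge4$ the best known ranges are the following, each enlarged by an $\varepsilon>0$ depending on $L$ and $\Omega$.

| Estimate | Range | References |
|---|---|---|
| $(CZ_p)$, either boundary condition | $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$ | [GSS, G1, G2] |
| $(D_p)$ | $2\le p\le\frac{2(d-1)}{d-3}$ | [S3, S4] |
| $(R_p)$ and $(N_p)$ | $\frac{2(d-1)}{d+1}\le p\le2$ | [S3, S5] |

Kilty [Ki] obtained the same Dirichlet range for the Stokes system.

The endpoint $2$ is sharp already for the Laplacian [Ke]. The exponent $2(d-1)/(d-3)$ was known to be sharp for equations of order $2m\ge4$ when $4\le d\le2m+1$ [PV, S3]. Unbounded solutions near a conical point were known for equations with complex coefficients [MNP], which are not symmetric as real systems. To my knowledge, both the sharpness of the dimension-dependent endpoints and the weak maximum principle were open for symmetric second-order systems and for the Stokes system in every dimension $d\ge4$. See [G2, MP] for recent discussions of the optimal ranges.

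On convex domains, $(CZ_p)$ holds for all $p$ for the Laplacian (see [GS] for the Neumann condition). Bounds for the top-order derivatives in the energy are known for systems of Uhlenbeck type [CiM], for the bilaplacian [MM], and for real higher-order equations in the plane [KM1].

### New results

**Theorem A.** *Let $d\ge4$. Each of the four estimates holds for all symmetric systems on all bounded Lipschitz domains in $\mathbb R^d$ with connected boundary if and only if $p$ lies in the corresponding range in the table.*

The new assertion is the sharpness of every dimension-dependent endpoint. In our examples $N$ depends only on $d$. The domain is smooth except at one point, near which it is the exterior of a circular cone.

**Theorem B.** *Let $d\ge4$, and fix either boundary condition. There are a symmetric system, a bounded convex domain $\Omega$ that is smooth except at one point, and $f\in C(\overline\Omega)$ such that the solution of $Lu=\operatorname{div}f$ satisfies $\nabla u\notin L^p(\Omega)$ for some $p<\infty$.*

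The proof also gives a real scalar operator of order six whose Dirichlet problem in a convex cone in $\mathbb R^4$ has a solution with locally finite energy and unbounded third derivatives at the vertex.

Write the Lamé operator as $L_\kappa=\Delta+\kappa\nabla\operatorname{div}$, with $\kappa>-1$. It is a symmetric system. Its energy density is $|\nabla u|^2+\kappa|\operatorname{div}u|^2$ if $\kappa\ge0$, and $(1+\kappa)|\nabla u|^2+|\kappa|\sum_{i<j}|\partial_iu_j-\partial_ju_i|^2$ if $\kappa<0$.

**Theorem C.** *In each of the following cases there are a bounded Lipschitz domain in $\mathbb R^d$, smooth except at one point, and smooth Dirichlet data whose $H^1$ solution is not in $L^q$ for some $q<\infty$:*

1. *$L_\kappa$ with $d\ge4$ and $-1<\kappa<\kappa_0$, where $\kappa_0>-1$ is an absolute constant;*
2. *$L_\kappa$ with any $\kappa>-1$, $\kappa\ne0$, and $d\ge d(\kappa)$;*
3. *the Stokes system with $d\ge36$.*

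*In particular the weak maximum principle fails, and $(D_p)$ fails for large $p$.*

The parameters in case 1 are elliptic but not physical, whereas case 2 includes all physical parameters. We do not decide the maximum principle for the Stokes system when $4\le d\le35$, nor the analogue of Theorem B for $d=3$.

The main tool is a transfer principle, Theorem 4.2. It shows that singular exponents of higher-order equations are limits of singular exponents of symmetric second-order systems. We obtain it by penalizing the constraint that a tensor be a gradient, as in the Reissner–Mindlin approximation of a clamped plate. Cases 2 and 3 of Theorem C use a different mechanism: in high dimensions, an obstacle can accelerate a uniform flow.

We work with complex-valued solutions. All operators are real, so real or imaginary parts give real examples. We use standard interior and smooth-boundary regularity without comment. For the divergence equation and the Stokes system we refer to [Gal].

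## 2. Stability of singular exponents

We treat singular solutions as eigenvectors of a dilation. The following lemma is a variant of collectively compact spectral approximation [An].

**Lemma 2.1.** *Let $D$ be a bounded operator on a complex Hilbert space $H$, and let $J$ be a compact operator from $H$ to another Hilbert space. Let $X_k\subset H$ be closed $D$-invariant subspaces such that*
$$\|Du\|^2\le C\|u\|\,\|Ju\|\qquad(u\in X_k),\tag{2.1}$$
*with $C$ independent of $k$. Then each $D|_{X_k}$ is compact. Suppose also that $u_k\in X_k$, $u_k\to u\neq0$, and $Du=zu$ with $z\ne0$. Then for large $k$ the operators $D|_{X_k}$ have eigenvalues $z_k\to z$.*

*Proof.* By (2.1), $D$ maps weakly null sequences in $X_k$ to null sequences. This proves compactness. For the second claim it suffices to find the $z_k$ along a subsequence of any given subsequence.

Choose a closed subspace $Y\subset H$ of finite codimension $M$ on which $C\|Jv\|\le\frac14|z|^2\|v\|$. Let $\Pi_k$ be the orthogonal projection of $X_k$ onto $X_k\ominus(X_k\cap Y)$. Its rank is at most $M$, and $R_k=D(I-\Pi_k)$ has norm at most $|z|/2$ on $X_k$. For $|\zeta|>\frac34|z|$, define operators on $\operatorname{ran}\Pi_k$ by
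$$F_k(\zeta)=I-\Pi_k(\zeta-R_k)^{-1}D .$$
They are holomorphic in $\zeta$, and $\|F_k(\zeta)-I\|\le C'/|\zeta|$ uniformly in $k$.

We have $(z-R_k)u_k=D\Pi_ku_k+o(1)$. It follows that $\liminf\|\Pi_ku_k\|>0$ and $F_k(z)\Pi_ku_k\to0$. Hence $\det F_k(z)\to0$.

By Montel's theorem, a subsequence of $\det F_k$ converges locally uniformly. The limit vanishes at $z$ and tends to $1$ at infinity. Hurwitz's theorem therefore gives zeros $z_k\to z$ of $\det F_k$. If $F_k(z_k)y=0$ with $y\ne0$, then $v=(z_k-R_k)^{-1}Dy$ satisfies $\Pi_kv=y$ and $Dv=z_kv$. ∎

Besides symmetric systems, for which we put $m=1$, we consider scalar operators $P(\partial)$ with
$$P(\xi)=\sum_{|\alpha|=m}c_\alpha\xi^{2\alpha},\qquad\text{all }c_\alpha>0.\tag{2.2}$$
Their Dirichlet form is $a(u,v)=\int\sum c_\alpha\partial^\alpha u\,\overline{\partial^\alpha v}$. For systems, $a(u,v)=\int A\nabla u\cdot\overline{\nabla v}$.

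A *cone* is a set $\mathcal C_h=\{x_d>h(x')\}$, with $h$ Lipschitz and positively homogeneous of degree one. It is *smooth* if $h$ is smooth away from $0$.

A real number $\sigma$ is a *Dirichlet exponent* in a cone $\mathcal C$ if there is a nonzero $u\in H^m_{\rm loc}(\mathbb R^d)$ that vanishes outside $\mathcal C$, solves the equation in $\mathcal C$, and is homogeneous of a complex degree with real part $\sigma$. *Neumann exponents* of symmetric systems are defined likewise, using solutions in $H^1_{\rm loc}(\overline{\mathcal C})$ with zero conormal derivative in the weak sense.

**Remark 2.2.** Let $X$ be the space of finite-energy solutions in $\mathcal C\cap B_1$ that satisfy the boundary condition on $\partial\mathcal C\cap B_1$. Put $Du(x)=u(x/2)$. If $D|_X$ is compact and has an eigenvalue $z\neq0$, then $-\log_2|z|$ is an exponent.

Indeed, the eigenspace is finite-dimensional and invariant under the continuous semigroup $u\mapsto u(r\,\cdot)$, $0<r\le1$. An eigenvector of the generator is homogeneous of a degree $\gamma$ with $2^{-\gamma}=z$. It extends to $\mathcal C$ by homogeneity.

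Next we vary the domain. Fix a ball $B$ centered at $0$. If $G$ is the region above a Lipschitz graph, put
$$X(G)=\{u\in H^m(B):\ u=0\text{ on }B\setminus G,\quad a(u,\varphi)=0\text{ for all }\varphi\in H^m_0(G\cap B)\}.$$
Testing with $\eta u$, where $0\le\eta\in C_c^\infty(B)$, gives for $B'\Subset B$
$$\|u\|_{H^m(B')}^2\le C\|u\|_{H^m(B)}\|u\|_{H^{m-1}(B)}\qquad(u\in X(G)),\tag{2.3}$$
with $C$ independent of $G$. This yields (2.1) for dilations, with $J$ the embedding of $H^m(B)$ in $H^{m-1}(B)$.

**Lemma 2.3.** *Suppose that $u_k'\to u$ and $u_k''\to u$ in $H^m(B)$, where $u_k'$ vanishes on $B\setminus G_k$ and $u_k''$ solves the equation in $G_k\cap B$. Then $u$ is a limit of elements of $X(G_k)$.*

*Proof.* Let $\varphi_k\in H^m_0(G_k\cap B)$ satisfy $a(\varphi_k,\cdot)=a(u_k''-u_k',\cdot)$ on that space. Then $\varphi_k\to0$ and $u_k'+\varphi_k\in X(G_k)$. ∎

**Corollary 2.4.** *If $h_k\to h$ uniformly on the unit sphere, then every Dirichlet exponent in $\mathcal C_h$ is a limit of Dirichlet exponents in $\mathcal C_{h_k}$.*

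*Proof.* Let $u$ be the homogeneous solution, and put $\delta_k=\max_{|x'|\le1}|h_k-h|$. Apply Lemma 2.3 in $B_1$ with $u_k'=u(\cdot-\delta_ke_d)$ and $u_k''=u(\cdot+\delta_ke_d)$. Then use Lemma 2.1 and Remark 2.2. ∎

Averaging $h$ over rotations, against a smooth approximate identity on $SO(d-1)$, produces smooth $h_k\to h$. This averaging preserves convexity, evenness and Lipschitz bounds.

## 3. Polyharmonic functions outside a thin cone

The following fact is known (see [KMR, PV]). We include a proof.

**Lemma 3.1.** *Let $d\ge4$ and $m=\lfloor d/2\rfloor$. Let $\theta(x)$ be the angle between $x$ and $-e_d$. In the cones $\{\theta>1/k\}$, the operator $\Delta^m$ has Dirichlet exponents tending to $m-(d-1)/2$ as $k\to\infty$.*

*Proof.* Fix a smooth $\chi$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Put $\chi_k=\chi(-\log\theta/\log k)$. It vanishes for $\theta\le1/k$, equals $1$ for $\theta\ge k^{-1/2}$, and satisfies
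$$|\nabla^j\chi_k|\le C(\log k)^{-1}(|x|\theta)^{-j}\qquad(1\le j\le m).$$

If $d=2m+1$, let $u=1$. Polar coordinates give $\|\nabla^j\chi_k\|^2_{L^2(B_1)}\le C/\log k$ for $1\le j\le m$. Thus $\chi_ku\to u$ in $H^m(B_1)$.

If $d=2m$, let $u=(|x|+x_d)^{1/2}$. With $\zeta=x_d+i|x'|$, we have
$$\int_0^\infty\log\frac{|x+te_d|}{t}\,\frac{dt}{\sqrt t}=\operatorname{Re}\int_0^\infty\log\Big(1+\frac\zeta t\Big)\frac{dt}{\sqrt t}=2\pi\operatorname{Re}\sqrt\zeta=\pi\sqrt2\,u .$$
Since $\Delta^m\log|x|=0$ in $\mathbb R^{2m}\setminus\{0\}$, it follows that $\Delta^mu=0$ where $\theta>0$. Near the ray $\theta=0$ we have $u=|x'|(|x|-x_d)^{-1/2}$. So on $B_1$ all derivatives of $\chi_ku$ of order at most $m$ are bounded by $C|x|^{1/2-m}\theta^{1-m}$, which lies in $L^2(B_1)$. By dominated convergence, $u\in H^m(B_1)$ and $\chi_ku\to u$ in $H^m(B_1)$.

In both cases $u$ is homogeneous of degree $m-(d-1)/2$. Apply Lemma 2.3 with $u_k'=\chi_ku$ and $u_k''=u$, followed by Lemma 2.1 and Remark 2.2. ∎

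## 4. Transfer to second-order systems

Fix a cone $\mathcal C\subset\mathbb R^d$, $d\ge3$. The domain $\Omega_1=\mathcal C\cap B_1$ is Lipschitz and star-shaped with respect to a small ball centered at $e_d/2$.

We use the following theorem of Costabel and McIntosh [CM]. On such a domain there are linear operators $\mathcal R$ and $\mathcal T$ on differential forms, lowering the degree by one, such that
$$\mathcal R:H^s(\Omega_1)\to H^{s+1}(\Omega_1),\qquad\mathcal T:H_0^s(\Omega_1)\to H_0^{s+1}(\Omega_1)$$
are bounded for integers $s\ge0$. On forms of degrees $1,\dots,d-1$ they satisfy
$$\mathrm d\mathcal R+\mathcal R\mathrm d=I,\qquad\mathrm d\mathcal T+\mathcal T\mathrm d=I.$$
In the statements about $\mathcal T$, forms are extended by zero.

### Penalization

Let $a$ be the form of a symmetric system, and let $\mathcal B$ be a homogeneous first-order operator with real constant coefficients. Put $b(U,V)=\int_{\Omega_1}\mathcal BU\cdot\overline{\mathcal BV}$. For $\varepsilon>0$, the form $b+\varepsilon a$ defines a symmetric system $L^\varepsilon$.

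In the Neumann case let $\mathcal H=H^1(\Omega_1)$. In the Dirichlet case let $\mathcal H$ be the subspace with zero trace on $\partial\mathcal C\cap B_1$. Let $\mathcal V\subset\mathcal H$ be the subspace with zero trace on $\mathcal C\cap\partial B_1$, and let $\mathcal V_0=\mathcal V\cap\ker\mathcal B$. Define
$$X_\varepsilon=\{U\in\mathcal H:\ (b+\varepsilon a)(U,\mathcal V)=0\}\quad(\varepsilon>0),$$
$$X_0=\{U\in\mathcal H:\ b(U,\mathcal V)=0,\ a(U,\mathcal V_0)=0\}.$$
These spaces are closed and invariant under $DU(x)=U(x/2)$. We need one hypothesis.

**(H)** For each $V\in\mathcal H$ vanishing outside $B_{3/4}$ there is $V_1\in\mathcal V$ with $\mathcal BV_1=\mathcal BV$ and $\|V_1\|_{H^1}\le C(\|\mathcal BV\|_2+\|V\|_2)$.

**Proposition 4.1.** *Assume (H). Then $D|_{X_0}$ is compact. If it has an eigenvalue $z\ne0$, then for small $\varepsilon$ the systems $L^\varepsilon$ have exponents in $\mathcal C$, for the chosen boundary condition, that tend to $-\log_2|z|$ as $\varepsilon\to0$.*

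*Proof.* Let $0\le\varepsilon\le1$ and $U\in X_\varepsilon$. Take a real $\eta\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$. Test $b+\varepsilon a$ with $\eta^2U$, and apply the Cauchy–Schwarz inequality to its nonnegative integrand. This gives $\|\eta\mathcal BU\|_2\le C\|U\|_2$, uniformly in $\varepsilon$.

Hence (H), applied to $V=\eta^2U$, gives $V_1$ with $\|V_1\|_{H^1}\le C\|U\|_2$. Since $\eta^2U-V_1\in\mathcal V_0$, we have $a(U,\eta^2U)=a(U,V_1)$, both for $\varepsilon>0$ and for $\varepsilon=0$. Therefore
$$\|\eta\nabla U\|_2^2\le C\|\nabla U\|_2\|U\|_2 .$$
This proves (2.1) uniformly for $0\le\varepsilon\le1$.

Now let $U\in X_0$. By the Lax–Milgram theorem there is $V_\varepsilon\in\mathcal V$ with $U+V_\varepsilon\in X_\varepsilon$. Testing with $V_\varepsilon$ gives
$$\varepsilon^{-1}\|\mathcal BV_\varepsilon\|_2^2+a(V_\varepsilon,V_\varepsilon)=-a(U,V_\varepsilon).$$
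So $V_\varepsilon$ is bounded in $H^1$, and all its weak limit points as $\varepsilon\to0$ lie in $\mathcal V_0$. The right side therefore tends to zero, and $V_\varepsilon\to0$ in $H^1$. Lemma 2.1 and Remark 2.2 finish the proof. ∎

**Theorem 4.2 (transfer principle).**

(a) *Let $\sigma$ be a Dirichlet exponent in $\mathcal C$ of an operator (2.2) with $m\ge2$. Then $\sigma-m+1$ is a limit of Dirichlet exponents of symmetric systems in $\mathcal C$. For $\Delta^2$, these systems are the Lamé systems $L_\kappa$ with $\kappa\downarrow-1$.*

(b) *Every Dirichlet exponent of a symmetric system in $\mathcal C$ is a limit of Neumann exponents of symmetric systems in $\mathcal C$.*

*Proof of (a).* Write $\nabla^kv=(\partial^\alpha v)_{|\alpha|=k}$. For an array $V=(V_\alpha)_{|\alpha|=k}$, put
$$\mathcal B_kV=\big(\partial_iV_{\alpha+e_j}-\partial_jV_{\alpha+e_i}\big)_{i<j,\ |\alpha|=k-1}.$$
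We claim that for $k,s\ge1$ and $V\in H^s_0(\Omega_1)$ there is $v\in H_0^{s+k}(\Omega_1)$ with
$$\|V-\nabla^kv\|_{H^s}\le C\|\mathcal B_kV\|_{H^{s-1}}.\tag{4.1}$$

For $|\alpha|=k-1$, set $\omega_\alpha=\sum_iV_{\alpha+e_i}\mathrm dx_i$ and $W_\alpha=\mathcal T\omega_\alpha\in H_0^{s+1}$. Since $\omega_\alpha-\mathrm dW_\alpha=\mathcal T\mathrm d\omega_\alpha$, we have
$$\|V_{\alpha+e_i}-\partial_iW_\alpha\|_{H^s}\le C\|\mathcal B_kV\|_{H^{s-1}}.\tag{4.2}$$
This proves (4.1) for $k=1$. If $k\ge2$ and $|\alpha|=k-2$, then (4.2) compares both $\partial_iW_{\alpha+e_j}$ and $\partial_jW_{\alpha+e_i}$ with $V_{\alpha+e_i+e_j}$. Thus $\|\mathcal B_{k-1}W\|_{H^s}\le C\|\mathcal B_kV\|_{H^{s-1}}$. Applying (4.1) to $W$ with indices $(k-1,s+1)$, and then using (4.2), completes the induction.

Now take $\mathcal B=\mathcal B_{m-1}$ and
$$a(U,V)=\int\sum_{|\alpha|=m-1}\sum_{i=1}^d\frac{\alpha_i+1}{m}\,c_{\alpha+e_i}\,\partial_iU_\alpha\,\overline{\partial_iV_\alpha}.$$
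This is the form of a symmetric system, and $a(\nabla^{m-1}u,\nabla^{m-1}v)$ is the Dirichlet form of $P(\partial)$. By (4.1), (H) holds with $V_1=V-\nabla^{m-1}v$, and $\mathcal V_0=\nabla^{m-1}H^m_0(\Omega_1)$.

Let $u$ be a homogeneous solution with exponent $\sigma$. Then $U=\nabla^{m-1}u$ belongs to $X_0$ and is an eigenvector of $D$, with an eigenvalue of modulus $2^{-(\sigma-m+1)}$. It is nonzero because $u$ is not a polynomial. Proposition 4.1 now applies.

For $P=|\xi|^4$ we have $a(U,U)=\int|\nabla U|^2$, so $L^\varepsilon=(1+\varepsilon)\Delta-\nabla\operatorname{div}$. This is a multiple of $L_\kappa$ with $\kappa=-1/(1+\varepsilon)$.

*Proof of (b).* We use stress functions. Let $U$ be a homogeneous Dirichlet solution of $\operatorname{div}(A\nabla U)=0$, of degree $\gamma$.

The new unknown is an $N$-tuple $\Phi=(\Phi^\ell)$ of antisymmetric $d\times d$ matrices. Put $(\operatorname{div}\Phi)^\ell_i=\sum_j\partial_j\Phi^\ell_{ij}$. Identify antisymmetric matrices with $(d-2)$-forms and vector fields with $(d-1)$-forms, so that divergence becomes $\mathrm d$. In the Neumann setting take
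$$\mathcal B\Phi=A^{-1/2}\operatorname{div}\Phi,\qquad a(\Phi,\Psi)=\int\nabla\Phi\cdot\overline{\nabla\Psi}.$$
Choose $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Then (H) holds with
$$V_1=V-\mathrm d(\chi\mathcal RV)=\chi\,\mathcal R\mathrm dV-\mathrm d\chi\wedge\mathcal RV .$$

The nonzero field $F=A\nabla U$ is divergence free. So $\Phi=\mathcal RF\in H^1(\Omega_1)$ satisfies $\operatorname{div}\Phi=F$. For $V\in\mathcal V$, extended by zero to $\mathcal C$, we have
$$b(\Phi,V)=\int_{\mathcal C}\nabla U\cdot\overline{\operatorname{div}V}=0,$$
because $U$ has zero trace on $\partial\mathcal C$ and $\operatorname{div}V$ is divergence free. After subtracting from $\Phi$ its $a$-orthogonal projection onto $\mathcal V_0$, we may assume that $\Phi\in X_0$.

Consider the closed $D$-invariant space $Y=\{\Psi\in X_0:\operatorname{div}\Psi\in\mathbb CF\}$. Define a bounded functional $\varphi$ on $Y$ by $\operatorname{div}\Psi=\varphi(\Psi)F$. Then $\varphi(\Phi)=1$ and $\varphi\circ D=2^{-\gamma}\varphi$. Since $D|_Y$ is compact, the Fredholm alternative shows that $2^{-\gamma}$ is an eigenvalue of $D|_Y$. Proposition 4.1 applies again. ∎

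## 5. Proofs of Theorem A and Theorem C(1)

Let $\mathcal C=\mathcal C_h$ be a smooth cone. Round off the edge of $\mathcal C\cap B_2$ by using a smooth regularized maximum in the inequality $\max(h(x')-x_d,|x|^2-4)<0$. This gives a bounded Lipschitz domain $\Omega$ with connected boundary and $\mathcal C\cap B_1\subset\Omega\subset\mathcal C$. It is smooth away from $0$, and it is convex if $\mathcal C$ is convex.

**Proposition 5.1.** *Let $\sigma<1$, $\sigma\neq0$, be a Dirichlet or Neumann exponent of $L$ in $\mathcal C$. Then the following statements hold on $\Omega$.*

1. *For the same boundary condition, some $f\in C(\overline\Omega)$ has a solution with $\nabla u\notin L^p$ whenever $p(1-\sigma)\ge d$. For such $p$, both $(CZ_p)$ and $(CZ_{p'})$ fail.*
2. *In the Dirichlet case, some solution with smooth data is not in $L^q$ whenever $-q\sigma\ge d$. If $-p\sigma>d-1$, then $(D_p)$ and $(R_{p'})$ fail.*
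3. *In the Neumann case, $(N_{p'})$ fails if $-p\sigma>d-1$.*

*Proof.* Let $U$ be the homogeneous solution. It is smooth on $\overline{\mathcal C}\setminus\{0\}$. Fix $\eta\in C_c^\infty(B_1)$ equal to $1$ near $0$. We use the standard inequality
$$\|v\|_{L^{pd/(d-1)}(\Omega)}\le C\|v^*\|_{L^p(\partial\Omega)}.\tag{5.1}$$
Note also that the trace and the conormal derivative of $U$ cannot both vanish on $\partial\mathcal C\cap B_1$. Otherwise the zero extension of $U$ would solve $LU=0$ in $B_1$, and would vanish by analyticity.

(1) In the Dirichlet case take $u=\eta U$. Then $Lu$ is smooth on $\overline\Omega$ and vanishes near $0$, so it is the divergence of a smooth $f$.

In the Neumann case take $u=U$, and put $f_0=(1-\eta)A\nabla U$. The function $\operatorname{div}f_0=-(A\nabla U)\nabla\eta$ is smooth. It has mean zero, as one sees by testing the equation with $\eta$ times a constant vector. Bogovskiĭ's theorem gives $w\in W_0^{1,2d}(\Omega)$ with $\operatorname{div}w=\operatorname{div}f_0$. Then $f=f_0-w$ is continuous on $\overline\Omega$, and testing the equation with $\eta v$ shows that
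$$\int_\Omega A\nabla U\cdot\nabla v=\int_\Omega f\cdot\nabla v\qquad(v\in H^1(\Omega)).\tag{5.2}$$

In both cases homogeneity gives $\nabla u\notin L^p$. The map $f\mapsto\nabla u$ is self-adjoint on $L^2$, so $(CZ_{p'})$ fails as well.

(2) The solution $U$ has the smooth boundary data $(1-\eta)U$, and $U\notin L^q$ if $-q\sigma\ge d$. By (5.1), $(D_p)$ fails.

Next choose $g\in C_c^\infty(B_1)$ with $\int_{\mathcal C}A\nabla U\cdot\nabla g\neq0$. For $0<r<1$, let $v_r$ be the solution with data $g_r=g(\cdot/r)$. Both $v_r-g_r$ and $\eta U$ lie in $H_0^1(\Omega)$. Hence, for some $c>0$,
$$c\,r^{\sigma+d-2}=\Big|\int_\Omega A\nabla U\cdot\nabla g_r\Big|=\Big|\int_\Omega A\nabla\big((1-\eta)U\big)\cdot\nabla v_r\Big|\le C\|\nabla v_r\|_{L^1(\Omega)}.$$
If $(R_{p'})$ held, the right side would be at most $Cr^{(d-1)/p'-1}$. Letting $r\to0$ would give $-p\sigma\le d-1$.

(3) Let $v$ solve the Neumann problem with bounded data $g$ of mean zero. By (5.2),
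$$\int_{\partial\Omega}U\cdot g=\int_\Omega f\cdot\nabla v .$$
If $(N_{p'})$ held, this would be bounded by $C\|g\|_{L^{p'}}$, and so $U\in L^p(\partial\Omega)$. But the trace of $U$ on $\partial\mathcal C$ is nonzero and homogeneous, which forces $-p\sigma<d-1$. ∎

**Proof of Theorem A.** By Lemma 3.1 and Theorem 4.2, symmetric systems in exteriors of circular cones have Dirichlet exponents, and also Neumann exponents, arbitrarily close to
$$m-\frac{d-1}2-(m-1)=\frac{3-d}2 .$$
So we can arrange $p(1-\sigma)>d$ for any given $p>2d/(d-1)$. We can also arrange $-p\sigma>d-1$ for any given $p>2(d-1)/(d-3)$. The conjugates of these thresholds are $2d/(d+1)$ and $2(d-1)/(d+1)$.

Proposition 5.1 now proves that all dimension-dependent endpoints are sharp. Sufficiency, and the sharpness of the endpoint $2$, are the known results quoted in Section 1. ∎

**Proof of Theorem C(1).** By Lemma 3.1, $\Delta^2$ has a Dirichlet exponent below $1$ in some cone $\mathcal C\subset\mathbb R^4$. By Theorem 4.2(a), every $L_\kappa$ with $\kappa$ sufficiently close to $-1$ has a homogeneous Dirichlet solution $U$ in $\mathcal C$ with negative exponent.

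For $d>4$, the field $(0,U)$ is such a solution in $\mathbb R^{d-4}\times\mathcal C$. Smooth this cone using Corollary 2.4. For all $d\ge4$, Proposition 5.1(2) then gives the conclusion. ∎

## 6. Convex domains: proof of Theorem B

We perturb the half-space solution $x_d^m$. The next formula is in the spirit of the boundary asymptotics of Kozlov and Maz'ya [KM2].

Let $P$ be as in (2.2). For $\theta\in S^{d-2}$, let $\tau_1(\theta),\dots,\tau_m(\theta)$ be the roots of $P(\theta,\tau)$ in the upper half-plane. Put $\Lambda(\theta)=\sum_j\operatorname{Im}\tau_j(\theta)$.

**Lemma 6.1.** *Let $h(y)=\int_{S^{d-2}}|\theta\cdot y|\,\varrho(\theta)\,d\theta$, with $\varrho$ real and continuous, and suppose that $h$ is smooth away from $0$. For small $t$, the operator $P(\partial)$ has a Dirichlet exponent in $\mathcal C_{th}$ of the form*
$$\gamma(t)=m+\frac{2t}\pi\int_{S^{d-2}}\Lambda\varrho\,d\theta+O(t^2).$$

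*Proof.* We twice use the following consequence of regularity at a flat boundary. If $Z\in H^m(B_1^+)$ solves $P(\partial)Z=0$ with zero Dirichlet data on $\{x_d=0\}$, then for some constant $c$,
$$r^{-m}Z(rx)\to c\,x_d^m\qquad(r\to0).\tag{6.1}$$

*Existence of $\gamma(t)$.* Extend $h$ to a function $\tilde h$ that is smooth on $\mathbb R^d\setminus\{0\}$ and homogeneous of degree one. For small $t$, the map $\Psi_t(x)=x+t\tilde h(x)e_d$ is a homogeneous diffeomorphism of $\mathbb R^d\setminus\{0\}$ that takes the half-space onto $\mathcal C_{th}$.

The pullback of $P(\partial)$ sends $|x|^\gamma\phi(x/|x|)$ to $|x|^{\gamma-2m}\mathcal A(t,\gamma)\phi$. For a fixed large $s$, this defines a smooth family of operators on the hemisphere $S_+$,
$$\mathcal A(t,\gamma):H^{s+2m}(S_+)\cap H_0^m(S_+)\to H^s(S_+).$$
The operator $\mathcal A(0,m)$ is, up to sign, a strongly elliptic Dirichlet operator. It is therefore Fredholm of index zero.

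Let $\phi_0=x_d^m|_{S_+}$. Consider the equation $\mathcal A(t,\gamma)(\phi_0+\psi)=0$ for real $\gamma$ and real $\psi\perp\phi_0$. Its linearization in $(\gamma,\psi)$ at $(t,\gamma,\psi)=(0,m,0)$ has index zero. A kernel element $(\dot\gamma,\dot\psi)$ gives the half-space solution $\dot\gamma x_d^m\log|x|+|x|^m\dot\psi$. By (6.1), $\dot\gamma=0$ and $\dot\psi$ is a multiple of $\phi_0$, so $\dot\psi=0$.

The implicit function theorem now gives smooth families $\gamma(t)$ and $\psi(t)$, and homogeneous Dirichlet solutions in $\mathcal C_{th}$,
$$u_t=\big(|x|^{\gamma(t)}(\phi_0+\psi(t))\big)\circ\Psi_t^{-1}.$$
The derivative of $u_t$ at $t=0$ is
$$w=\gamma'(0)\,x_d^m\log|x|+|x|^m\psi'(0)-m\tilde h\,x_d^{m-1}.$$
It solves $P(\partial)w=0$ in the half-space. On the boundary, $\partial_d^jw=0$ for $j\le m-2$ and $\partial_d^{m-1}w=-m!\,h$.

*Computation of $\gamma'(0)$.* On the upper half-plane let $F(\zeta)=\zeta^m\big(\frac{2i}{\pi\,m!}\log\zeta+c\big)$. Choose $c$ so that $F^{(m-1)}(\zeta)=\zeta(1+\frac{2i}\pi\log\zeta)$. Then $\operatorname{Re}F^{(m-1)}(\zeta)=|\zeta|$ for real $\zeta$.

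Put $P_+(\theta,\tau)=\prod_j(\tau-\tau_j(\theta))$ and
$$W_\theta(x)=\operatorname{Re}\frac1{2\pi i}\oint\frac{F(\theta\cdot x'+\tau x_d)}{P_+(\theta,\tau)}\,d\tau .$$
The contour is fixed, lies in the upper half-plane, and encloses all the $\tau_j(\theta)$. By Cauchy's theorem, $P(\partial)W_\theta=0$ for $x_d>0$. The functions $W_\theta$ are uniformly bounded in $H^m(B_1^+)$, since $F^{(m)}$ has only a logarithmic singularity.

The integral $\frac1{2\pi i}\oint\tau^jP_+^{-1}d\tau$ equals $0$ for $0\le j\le m-2$, equals $1$ for $j=m-1$, and equals $\sum_l\tau_l$ for $j=m$. Hence on the boundary $\partial_d^jW_\theta=0$ for $j\le m-2$ and $\partial_d^{m-1}W_\theta=|\theta\cdot x'|$. The same identities give
$$r^{-m}W_\theta(rx)=W_\theta(x)-\frac{2\Lambda(\theta)}{\pi\,m!}\,x_d^m\log r .$$
Thus $Z=w+m!\int W_\theta\,\varrho(\theta)\,d\theta$ is a solution with zero Dirichlet data, and
$$r^{-m}Z(rx)=Z(x)+\Big(\gamma'(0)-\frac2\pi\int\Lambda\varrho\Big)x_d^m\log r .$$
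By (6.1), the expression in parentheses vanishes. ∎

In three or more variables, convexity of $h$ does not force $\varrho\ge0$, because not every symmetric convex body is a zonoid. We use Hlawka's inequality, a classical test for zonoids, to make the first variation negative.

**Lemma 6.2.** *There is a convex function $h(y)=\int_{S^2}|\theta\cdot y|\varrho(\theta)\,d\theta$ on $\mathbb R^3$, smooth away from $0$ and with $\varrho$ continuous, such that*
$$\int_{S^2}|\theta_1\theta_2\theta_3|^{1/3}\varrho(\theta)\,d\theta<0.$$

*Proof.* For $I\subset\{1,2,3\}$, let $y_I$ be $y$ with the coordinates outside $I$ set to zero. For $g$ Lipschitz and homogeneous of degree one, put
$$\delta g(y)=\sum_I(-1)^{3-|I|}g(y_I),\qquad\mathcal J(g)=\int_{S^2}\frac{\delta g(y)}{|y_1y_2y_3|^{4/3}}\,dS .$$
We have $|\delta g|\le4\operatorname{Lip}(g)\min_i|y_i|$. On the sphere, $\min_i|y_i|\le C|y_1y_2y_3|^{1/2}$. So the integrand is dominated by the integrable function $C\operatorname{Lip}(g)|y_1y_2y_3|^{-5/6}$.

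For $g_1=|y_1+y_2+y_3|$, Hlawka's inequality on the real line says that $\delta g_1\ge0$. Also $\delta g_1(1,1,-1)=2$. Thus $c_1=\mathcal J(g_1)>0$.

If $G$ is homogeneous of degree $-3$ and $T$ is invertible, then $\int_{S^2}G(Ty)\,dS=|\det T|^{-1}\int_{S^2}G\,dS$. Taking $T=\operatorname{diag}(\theta_1,\theta_2,\theta_3)$, we obtain
$$\mathcal J(|\theta\cdot y|)=c_1|\theta_1\theta_2\theta_3|^{1/3}.\tag{6.2}$$

On the other hand, the even convex function
$$h_0(y)=\max_{i<j}(|y_i|+|y_j|)=\sum_i|y_i|-\min_i|y_i|$$
has $\delta h_0=-\min_i|y_i|$. Hence $\mathcal J(h_0)<0$. Averaging over rotations and using dominated convergence, we find an even convex $h$, smooth away from $0$, with $\mathcal J(h)<0$.

Every smooth even function on the sphere is the cosine transform of a continuous function [Sc, §3.5]. So $h$ has the stated form. Fubini's theorem and (6.2) finish the proof. ∎

**Proof of Theorem B.** On $\mathbb R^4$ take
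$$P_\varepsilon(\xi)=\xi_4^6+\xi_1^2\xi_2^2\xi_3^2+\varepsilon|\xi|^6,\qquad\varepsilon>0.$$
This has the form (2.2) with $m=3$. The function $\Lambda_\varepsilon$ is half the sum of $|\operatorname{Im}\tau|$ over all six roots. By continuity of roots, $\Lambda_\varepsilon(\theta)\to2|\theta_1\theta_2\theta_3|^{1/3}$ uniformly as $\varepsilon\to0$.

Take $h$ from Lemma 6.2, and fix $\varepsilon$ with $\int\Lambda_\varepsilon\varrho<0$. By Lemma 6.1, for small $t>0$ the operator $P_\varepsilon(\partial)$ has a Dirichlet exponent in $(2,3)$ in the convex cone $\mathcal C_{th}$. By Theorem 4.2(a), some symmetric system has a Dirichlet exponent in $(0,1)$ in that cone.

For $d>4$, add to this system the Laplacian in $d-4$ new variables. The same function is then a homogeneous solution in the convex cone $\mathbb R^{d-4}\times\mathcal C_{th}$. Corollary 2.4 gives a smooth convex cone with a Dirichlet exponent in $(0,1)$.

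For every $d\ge4$, Theorem 4.2(b) then gives a symmetric system with a Neumann exponent in $(0,1)$ in the same smooth convex cone. Proposition 5.1(1) completes the proof. ∎

## 7. The Stokes and Lamé systems: proof of Theorem C(2) and C(3)

Put $n=d-1$. Let $\beta=\kappa/(1+\kappa)<1$ for the Lamé system and $\beta=1$ for the Stokes system. Up to a constant factor, the fundamental matrix in $\mathbb R^n$ is
$$\Gamma(y)=|y|^{2-n}\big[(2-\beta)I+\beta(n-2)\,\hat y\otimes\hat y\big],\qquad\hat y=y/|y|.$$

In the Stokes case, solutions, test fields, extensions and approximating fields are required to be divergence free. With this convention and $a(u,v)=\int\nabla u\cdot\overline{\nabla v}$, the definition of $X(G)$ and the proof of Lemma 2.3 are unchanged. Inequality (2.3) needs a new proof, which is Step 5.

### Step 1. An obstacle that accelerates a uniform flow

Let $T=\operatorname{diag}(\delta,\delta,1,\dots,1)$, and let $K^0$ be the image of the closed unit ball under $T$. Let $\mu$ be the image under $T$ of the normalized surface measure $d\omega$ on $S^{n-1}$.

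We first recall why $\Gamma*\mu$ is constant on $K^0$, as in Oberbeck's solution for flow past an ellipsoid. Write $\mathcal N=|y|^{2-n}$. Classically, $\mathcal N*\mu$ is constant in $K^0$, and $\mathcal N*1_{K^0}$ is a quadratic polynomial there. Since $y_j\mu$ is a multiple of $\partial_j1_{K^0}$, the function
$$(y_j\mathcal N)*\mu=y_j(\mathcal N*\mu)-\mathcal N*(y_j\mu)$$
is affine in $K^0$. As $\Gamma_{ij}=2\delta_{ij}\mathcal N-\beta\,\partial_i(y_j\mathcal N)$, it follows that $\Gamma*\mu$ equals a constant matrix $Q$ on $K^0$. Evaluating at the center gives $Q=\int\Gamma(T\omega)\,d\omega$, which is diagonal.

As $\delta\to0$,
$$I_\delta:=\int|T\omega|^{2-n}d\omega\ \longrightarrow\ \int(\omega_3^2+\dots+\omega_n^2)^{(2-n)/2}d\omega=\infty,$$
whereas
$$\int\delta^2(\omega_1^2+\omega_2^2)|T\omega|^{-n}d\omega\le\frac{\delta^2}{\det T}=1 .$$
By symmetry in the last $n-2$ coordinates, therefore,
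$$Q/I_\delta\to Q_*=\operatorname{diag}(2-\beta,\,2-\beta,\,2,\dots,2).$$

We seek a real vector $f$ and a unit vector $\theta$ with
$$Q_*f\cdot\Gamma(\theta)f<0.\tag{7.1}$$
If $\beta<0$, take $f=\theta=e_3$. The left side is $2(2+\beta(n-3))$, which is negative for large $n$.

If $0<\beta\le1$, take $f=\sqrt2e_1+e_3$. The angle $\phi$ between $f$ and $Q_*f$ is positive and independent of $n$. Take $\theta$ parallel to $f/|f|-Q_*f/|Q_*f|$. Then
$$\frac{Q_*f\cdot\Gamma(\theta)f}{|Q_*f|\,|f|}=(2-\beta)\cos\phi-\frac{\beta(n-2)}2(1-\cos\phi),$$
which is again negative for large $n$. For $\beta=1$ we have $\cos\phi=2\sqrt2/3$, and the condition becomes
$$n-2>16+12\sqrt2=32.97\ldots$$
This holds for $n\ge35$, that is, for $d\ge36$.

From now on assume (7.1), and fix $\delta$ with $Qf\cdot\Gamma(\theta)f<0$. The flow $U=Qf-(\Gamma*\mu)f$ vanishes on $K^0$ and tends to $c=Qf$ at infinity. For all large $R$,
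$$|U(R\theta)|^2=|c|^2-2R^{2-n}\,Qf\cdot\Gamma(\theta)f+o(R^{2-n})>|c|^2 .$$

Translate $R\theta$ to the origin and rescale. We obtain an ellipsoid $K$ with center $y_0$, $|y_0|=1/2$. Write $K_s=y_0+s(K-y_0)$. Taking $R$ large, we may assume that $K_2\subset B(y_0,\varepsilon_0)$, where $\varepsilon_0$ is a small absolute constant.

Let $\mathcal K$ be the space of $H^1$ fields on the interior of $K$, divergence free in the Stokes case. For $g\in\mathcal K$, let $\mathcal Eg$ be the decaying finite-energy extension of $g$ that solves the system outside $K$. It is the convolution of $\Gamma$ with an $H^{-1}$ distribution supported in $K$. So $\|\nabla\mathcal Eg\|_2\le C\|g\|$, and
$$|\nabla^l\mathcal Eg(y)|\le C_l\|g\|(1+|y|)^{2-n-l}\qquad(y\notin K_2).\tag{7.2}$$

Define a real matrix $M$ by $Me=e-\mathcal Ee(0)$ for constant vectors $e$. We have shown that $z=|Mc|/|c|>1$. Choose an orthogonal matrix $O$ with $O^2=I$ and $OMc=zc$. A reflection or the identity will do.

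### Step 2. A self-similar solution in $\mathbb R^n$

For small $\rho>0$ put
$$S=\rho O,\qquad Dw(y)=Ow(Sy),\qquad E=\{0\}\cup\bigcup_{j\in\mathbb Z}S^jK .$$
The map $D$ preserves the system. Fix a closed disc centered at $z$ that lies in $\{|\zeta|>1\}$ and contains no other eigenvalue of $OM$. For $\zeta$ in this disc, define an operator on $\mathcal K$ by
$$A_\rho(\zeta)g=\sum_{j\ne0}\zeta^{-j}(D^j\mathcal Eg)|_K .$$

By (7.2), the following estimates hold in $C^2(K)$:
$$D^j\mathcal Eg=O^j\mathcal Eg(0)+\mathcal O(\rho^j\|g\|)\quad(j\ge1),\qquad D^j\mathcal Eg=\mathcal O(\rho^{|j|(n-2)}\|g\|)\quad(j\le-1).$$
Thus $A_\rho(\zeta)$ is compact and holomorphic in $\zeta$. As $\rho\to0$ it converges in norm, uniformly on the disc, to
$$A_0(\zeta)g=(\zeta O-I)^{-1}\mathcal Eg(0).$$
The equation $g+A_0(\zeta)g=0$ says that $g$ is a constant vector with $OMg=\zeta g$. So $I+A_0(\zeta)$ is invertible on the boundary of the disc but not at its center.

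Suppose that $I+A_\rho(\zeta)$ were invertible throughout the disc along a sequence $\rho\to0$. The inverses would be uniformly bounded on the boundary, and hence at $z$ by the maximum modulus principle. This is impossible, because $I+A_0(z)$ has a kernel. Therefore, for every small $\rho$, there are $\zeta$ in the disc and $g\neq0$ with $g+A_\rho(\zeta)g=0$.

Fix such $\rho,\zeta,g$, with $\rho$ so small that $\sqrt\rho<\varepsilon_0$ and $|\zeta|\rho^{(n-2)/2}<1$. The series
$$v=\sum_{j\in\mathbb Z}\zeta^{-j}D^j\mathcal Eg\tag{7.3}$$
converges in $H^1_{\rm loc}(\mathbb R^n)$. For $j\to+\infty$ this follows from $|\zeta|>1$. For $j\to-\infty$ it follows from the Sobolev inequality and the identity $\|\nabla D^jw\|_2=\rho^{|j|(n-2)/2}\|\nabla w\|_2$.

We have $Dv=\zeta v$ and $v=0$ on $K$, so $v=0$ on every $S^jK$. Moreover $v\ne0$. Otherwise $\mathcal Eg$ would equal minus the sum of the other terms, which solves the system near $K$. Then $\mathcal Eg$ would be an entire decaying solution, and hence zero.

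### Step 3. Lipschitz domains in $\mathbb R^{n+1}$

Choose a smooth nondecreasing $\ell:(0,\infty)\to(0,\infty)$ with $\ell(\rho r)=\rho\ell(r)$ and $\ell=1$ on $[2\rho,1]$. Choose a smooth $\chi_k:\mathbb R^n\to[0,2]$ that equals $2$ on $K$ and is supported in $K_{1+1/k}$. We take $\chi_k$ to be constant on each $\partial K_s$ and nonincreasing in $s$. Put $\psi_k(0)=0$ and
$$\psi_k(y)=-\ell(|y|)+\sum_{j\in\mathbb Z}\rho^j\chi_k(S^{-j}y),\qquad G_k=\{x_d>k\psi_k(x')\}.$$
The function $\psi_k$ is smooth away from $0$ and satisfies $\psi_k(Sy)=\rho\psi_k(y)$. In particular, it is Lipschitz.

Extend $O$ to $\mathbb R^d$ by $Oe_d=e_d$, and extend $S$ and $D$ accordingly. Then $SG_k=G_k$. With $B=B_5\subset\mathbb R^d$, the spaces $X(G_k)$ are $D$-invariant. The field $u(x)=(v(x'),0)$ lies in $H^1(B)$ and satisfies $Du=\zeta u$.

### Step 4. The field $u$ is a limit of elements of $X(G_k)$

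We check the hypotheses of Lemma 2.3.

Let $j_k$ be the largest integer with $k\rho^{j_k}\ge5$. Since $\psi_k=\rho^j$ on $S^jK$, the set $G_k\cap B$ does not meet $S^jK\times\mathbb R$ for $j\le j_k$. Hence the sum of the terms $j\ge-j_k$ in (7.3) provides $u_k''$.

To construct $u_k'$, choose $v_0\in H^1_{\rm loc}(\mathbb R^n)$ that equals $v$ for $|y|\ge1$ and vanishes on $K\cup\{|y|\le\rho\}$. In the Stokes case this is possible because $v$ has zero flux through the unit sphere. Put $v_j=\zeta^jD^{-j}v_0$. Then $v_j$ equals $v$ for $|y|\ge\rho^j$ and vanishes on $E\cup\{|y|\le\rho^{j+1}\}$. Also
$$\|v_j-v\|_{H^1}\le C\big(|\zeta|\rho^{(n-2)/2}\big)^j\to0\qquad(j\to\infty).$$

On $\{|y|<5\}$, the field $v_j$ agrees with $v_j-v_{-2}$. The latter belongs to $H^1_0$ of the smooth bounded domain $\{\rho^{j+1}<|y|<\rho^{-2}\}\setminus E$, so it can be approximated by test fields in that domain. Thus $v$ is a limit, in $H^1(\{|y|<5\})$, of fields $w$ that vanish near $E$.

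If $x\in B\setminus G_k$, then either $x'\in\bigcup_{j\ge0}S^jK_{1+1/k}$, or $x'=0$, or $\ell(|x'|)<5/k$. So for each such $w$, the field $(w(x'),0)$ vanishes on $B\setminus G_k$ for large $k$. A diagonal choice gives $u_k'$.

### Step 5. The uniform energy inequality for the Stokes system

We first prove a geometric fact.

*Claim.* Let $t\in\mathbb R$ and $\Sigma=\{\psi_k\ge t\}$. Every nonzero $y\notin\Sigma$ is the vertex of an infinite circular cone in $\mathbb R^n\setminus\Sigma$ whose aperture is independent of $k$, $t$ and $y$.

By self-similarity we may assume that $\rho<|y|\le1$. The set $\Sigma$ lies in the union of the ellipsoids $S^jK_2$ and the centered ball $\Sigma_0=\{0\}\cup\{\ell(|\cdot|)\le-t\}$. Since $-\ell(|y|)\le\psi_k(y)<t$, the radius of $\Sigma_0$ is less than $|y|$.

Suppose first that $|y|\le\sqrt\rho$. Then $\Sigma_0$ and the ellipsoids with $j\ge1$ lie in the ball of radius $|y|$, and thus on one side of a hyperplane through $y$. Seen from $y$, the ellipsoids with $j\le0$ lie within angle $C\varepsilon_0$ of the direction of $y_0$ or of $Oy_0$.

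Suppose next that $|y|>\sqrt\rho$. Then $t>-1$. So $\Sigma_0$ and the ellipsoids with $j\ge1$ lie in the ball of radius $2\rho$, which subtends an angle at most $C\varepsilon_0$ at $y$. The set $\Sigma\cap K_2=\{\chi_k\ge1+t\}$ is convex and does not contain $y$. The ellipsoids with $j\le-1$ are again seen within angle $C\varepsilon_0$ of $y_0$ or $Oy_0$.

In both cases, the directions from $y$ that meet $\Sigma$ lie in one hemisphere and three caps of radius $C\varepsilon_0$. The opposite hemisphere contains four uniformly separated caps of a fixed radius. For small $\varepsilon_0$, one of them avoids the three small caps. This proves the claim.

Next we show that every $f\in L^2(G_k\cap B_1)$ of mean zero can be written as
$$f=\operatorname{div}w,\qquad w\in H^1_0(G_k\cap B),\qquad\|\nabla w\|_2\le C\|f\|_2,\tag{7.4}$$
with $C$ independent of $k$.

The fixed Lipschitz domain $\mathcal W=\{1<|x'|<3,\ 1<x_d<3\}$ lies in every $G_k\cap B$. Take a fine finite net $\{y_i\}$ in the sphere $|y|=2$. Let $\mathbb B_i\subset\mathcal W$ be closed balls of a small fixed radius centered at $(y_i,2)$. Put
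$$U_i=\{x\in B:\ \operatorname{conv}(\{x\}\cup\mathbb B_i)\subset G_k\}.$$
Each $U_i$ is open and star-shaped with respect to $\mathbb B_i$.

Let $x\in G_k\cap B_1$ with $x'\ne0$. The cone given by the claim, with $t=x_d/k$, contains the horizontal projection of some $\mathbb B_i$. Since $G_k$ is stable under upward translation, $x\in U_i$. So the $U_i$ cover $G_k\cap B_1$ up to a null set.

Split $f=\sum f_i$ into pieces with disjoint supports, with $f_i=0$ outside $U_i$. Put $b_i=1_{\mathbb B_i}/|\mathbb B_i|$. Apply Bogovskiĭ's theorem in $U_i$ to $f_i-(\int f_i)b_i$. Its constant depends only on $d$ and on the ratio of $\operatorname{diam}U_i$ to the radius of $\mathbb B_i$. Apply it once more in $\mathcal W$ to $\sum(\int f_i)b_i$, which has mean zero. Adding the solutions proves (7.4).

Now let $U\in X(G_k)$, and let $0\le\eta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. Apply (7.4) to $f=\operatorname{div}(\eta U)=\nabla\eta\cdot U$, and test the equation with $\eta U-w$. This gives
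$$\|U\|_{H^1(B_{1/2})}^2\le C\|U\|_{H^1(B)}\|U\|_{L^2(B)}\tag{7.5}$$
uniformly in $k$. For the Lamé system, (7.5) is (2.3).

### Step 6. Conclusion

Since $5\rho<1/2$, inequality (7.5) implies (2.1). By Step 4 and Lemma 2.1, for large $k$ there is a nonzero $U\in X(G_k)$ with $DU=\zeta_kU$ and $|\zeta_k|>1$.

This relation extends $U$ to a solution in all of $G_k$ that vanishes on $\partial G_k$. The solution is smooth on $\overline{G_k}\setminus\{0\}$. For $j\ge1$,
$$\int_{B_{\rho^j}}|U|^q=\big(|\zeta_k|^q\rho^d\big)^j\int_{B_1}|U|^q .$$
If $|\zeta_k|^q\rho^d>1$, these nonzero integrals must all be infinite.

Finally, choose a bounded domain $\Omega\subset G_k$ with connected boundary that coincides with $G_k$ near $0$ and is smooth elsewhere. The boundary values of $U$ on $\partial\Omega$ are smooth and vanish near $0$, while $U\in H^1(\Omega)\setminus L^q(\Omega)$. By (5.1), $(D_p)$ fails for large $p$. ∎

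## References

[An] P. M. Anselone, *Collectively Compact Operator Approximation Theory and Applications to Integral Equations*, Prentice-Hall, 1971.

[CiM] A. Cianchi and V. Maz'ya, Global boundedness of the gradient for a class of nonlinear elliptic systems, *Arch. Ration. Mech. Anal.* 212 (2014).

[CM] M. Costabel and A. McIntosh, On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains, *Math. Z.* 265 (2010).

[DK] B. Dahlberg and C. Kenig, $L^p$ estimates for the three-dimensional systems of elastostatics on Lipschitz domains, *Lecture Notes in Pure and Appl. Math.* 122 (1990).

[DKV] B. Dahlberg, C. Kenig and G. Verchota, Boundary value problems for the systems of elastostatics in Lipschitz domains, *Duke Math. J.* 57 (1988).

[DYY] H. Dong, D. Yang and S. Yang, Global BMO-Sobolev estimates for second-order linear elliptic equations on Lipschitz domains, arXiv:2409.19498.

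[FKV] E. Fabes, C. Kenig and G. Verchota, The Dirichlet problem for the Stokes system on Lipschitz domains, *Duke Math. J.* 57 (1988).

[Gal] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011, Chapters III–V.

[Gao] W. Gao, Layer potentials and boundary value problems for elliptic systems in Lipschitz domains, *J. Funct. Anal.* 95 (1991).

[G1] J. Geng, $W^{1,p}$ estimates for elliptic problems with Neumann boundary conditions in Lipschitz domains, *Adv. Math.* 229 (2012).

[G2] J. Geng, Higher order elliptic equations on nonsmooth domains, arXiv:2502.09339.

[GS] J. Geng and Z. Shen, The Neumann problem and Helmholtz decomposition in convex domains, *J. Funct. Anal.* 259 (2010).

[GSS] J. Geng, Z. Shen and L. Song, Uniform $W^{1,p}$ estimates for systems of linear elasticity in a periodic medium, *J. Funct. Anal.* 262 (2012).

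[Ke] C. Kenig, *Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems*, CBMS 83, AMS, 1994.

[Ki] J. Kilty, The $L^p$ Dirichlet problem for the Stokes system on Lipschitz domains, arXiv:0904.3904.

[KM1] V. Kozlov and V. Maz'ya, Boundary behavior of solutions to linear and nonlinear elliptic equations in plane convex domains, *Math. Res. Lett.* 8 (2001).

[KM2] V. Kozlov and V. Maz'ya, Asymptotic formula for solutions to elliptic equations near the Lipschitz boundary, *Ann. Mat. Pura Appl.* 184 (2005).

[KMR] V. Kozlov, V. Maz'ya and J. Rossmann, *Spectral Problems Associated with Corner Singularities of Solutions to Elliptic Equations*, AMS, 2001.

[MM] S. Mayboroda and V. Maz'ya, Boundedness of the Hessian of a biharmonic function in a convex domain, *Comm. Partial Differential Equations* 33 (2008).

[MNP] V. Maz'ya, S. Nazarov and B. Plamenevskii, Absence of a De Giorgi-type theorem for strongly elliptic equations with complex coefficients, *Zap. Nauchn. Sem. LOMI* 115 (1982).

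[MP] Q. Miao and F. Peng, The $L^p$ Neumann problem for the Stokes system in nonsmooth domains, arXiv:2607.15042.

[PV] J. Pipher and G. Verchota, The Dirichlet problem in $L^p$ for the biharmonic equation on Lipschitz domains, *Amer. J. Math.* 114 (1992); Maximum principles for the polyharmonic equation on Lipschitz domains, *Potential Anal.* 4 (1995).

[Sc] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[S1] Z. Shen, A note on the Dirichlet problem for the Stokes system in Lipschitz domains, *Proc. Amer. Math. Soc.* 123 (1995).

[S2] Z. Shen, Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators, *Ann. Inst. Fourier* 55 (2005).

[S3] Z. Shen, The $L^p$ Dirichlet problem for elliptic systems on Lipschitz domains, *Math. Res. Lett.* 13 (2006).

[S4] Z. Shen, Necessary and sufficient conditions for the solvability of the $L^p$ Dirichlet problem on Lipschitz domains, *Math. Ann.* 336 (2006).

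[S5] Z. Shen, The $L^p$ boundary value problems on Lipschitz domains, *Adv. Math.* 216 (2007).
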